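\documentclass[10pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Le}{\mathrm{Le}}
\newenvironment{proof}[1][Proof]{\noindent\textit{#1.} }{\hfill\rule{0.5em}{0.5em}\medskip}

\begin{document}

\title{\textbf{Flame propagation for multidimensional thermo-diffusive systems with arbitrary Lewis number}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the thermo-diffusive system of combustion theory in $\R^N$ when heat and fuel diffuse at different rates, possibly within an incompressible flow. This system has no comparison principle, and its planar waves may be unstable. For Arrhenius and power-law kinetics, and for every Lewis number, we prove that a large enough spark produces a flame which advances at a positive speed in all directions and leaves the adiabatic burnt state behind it. Any spark is enough if the order of the reaction does not exceed the Fujita exponent. For KPP kinetics in a periodic flow we determine the exact spreading set. The main step is a pointwise inequality stating that cold gas is almost unburnt. It is the counterpart of a property of prey-predator systems, and we obtain it by a multiscale argument.

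\vspace{0.2in}\noindent\textbf{Key words} Thermo-diffusive system, Lewis number, spreading speeds, persistence, Arrhenius kinetics, autocatalysis.

\vspace{0.1in}\noindent\textbf{2020 Mathematics Subject Classification} 35K57, 35B40, 80A25.
\end{abstract}

\section{Introduction}

This paper deals with the propagation of flames in the system
\begin{equation}\label{sys}
\begin{cases}
\partial_tT=L_1T+Yf(T)\\
\partial_tY=L_2Y-Yf(T)
\end{cases}\quad\text{for $t>0$ and $x\in\R^N$},
\end{equation}
where $T$ is the temperature and $Y$ the fuel fraction. A uniform mixture is heated at time zero:
\begin{equation}\label{init}
T(0,x)=T_0(x),\qquad Y(0,x)=1,
\end{equation}
with $T_0$ bounded and nonnegative. Our standing hypotheses are the following.

\begin{assumption}\label{ass:L}
For $i=1,2$, $L_i=\nabla\cdot(A_i(t,x)\nabla)$. The real matrices $A_i$ are measurable, not necessarily symmetric, and there is $\Lambda\geq1$ such that $|A_i|\leq\Lambda$ and $A_i\xi\cdot\xi\geq\Lambda^{-1}|\xi|^2$ for all $\xi\in\R^N$.
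\end{assumption}

\begin{assumption}\label{ass:f}
The function $f:[0,\infty)\to[0,\infty)$ satisfies:
\begin{itemize}
\item[$(a)$] $f$ is locally Lipschitz and nondecreasing, $f(0)=0$ and $f\not\equiv0$;
\item[$(b)$] $\log(2+f(s))=o(s)$ as $s\to\infty$;
\item[$(c)$] there is $E>0$ such that $f(s)\geq e^{-E/s}$ for all small $s>0$.
\end{itemize}
\end{assumption}

The main example is the classical model with Lewis number $\Le>0$,
\begin{equation}\label{flow}
\begin{split}
\partial_tT+q\cdot\nabla T&=\Delta T+Yf(T),\\
\partial_tY+q\cdot\nabla Y&=\Le^{-1}\Delta Y-Yf(T).
\end{split}
\end{equation}
If $q_j=\sum_k\partial_kS_{jk}$ for a bounded skew-symmetric matrix $S(t,x)$, then \eqref{flow} is \eqref{sys} with $A_1=I+S$ and $A_2=\Le^{-1}I+S$. This covers $q=0$ and all smooth periodic incompressible flows of mean zero, such as shear and cellular flows. Assumption~\ref{ass:f} covers the Arrhenius law $f(s)=e^{-E/s}$. It also covers $f(s)=s^p$ for every $p\geq1$, which describes the autocatalytic reaction $A+pB\to(p+1)B$.

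When $\Le=1$, the enthalpy $T+Y$ solves a linear equation and \eqref{flow} is essentially scalar. For $q=0$ its spreading properties have been known since the work of Aronson and Weinberger \cite{AW}. When $\Le\neq1$, planar travelling waves still exist \cite{BNS,Marion,BN}, but they can lose their stability to cellular or pulsating flames \cite{Siv}. One therefore cannot expect to describe general solutions by comparing them with a wave. The most basic question about the Cauchy problem is then whether a localized spark burns a region whose radius grows linearly in time.

To our knowledge, the answer was known in the following cases. If $q=0$ and $\Le\geq1$, the two heat kernels are ordered up to a constant, which gives $T\geq\Le^{-N/2}(1-Y)$ and reduces the question to a scalar one. For $q=0$, $N=1$ and the KPP kinetics $f(s)=s$, Chen and Qi \cite{CQ} obtained the spreading speed for unequal diffusivities. For KPP kinetics in shear flows, travelling waves and data with a prescribed exponential tail were studied in \cite{BHKR,HR}. These KPP results rest on the linear instability of the fresh mixture, which is absent when $f'(0)=0$. We know of no proof of linear spreading for Arrhenius or cubic kinetics when $\Le<1$, even without a flow, nor for an arbitrary Lewis number in a flow.

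The boundedness of $T$ has its own history. For $q=0$ it follows from the ordering of the kernels when $\Le\leq1$ \cite{MP}. For $\Le>1$ we refer to Collet and Xin \cite{CX}, to Herrero, Lacey and Vel\'azquez \cite{HLV}, and to La, Roquejoffre and Ryzhik \cite{LRR}, who obtained bounds uniform in time for constant coefficients and subexponential kinetics.

We draw on the work of Ducrot, Giletti and Matano \cite{DGM} on prey-predator systems. They replace the comparison principle by two observations. Where the predator is scarce, the prey must be close to its undisturbed level. And if the solution is restarted at a suitably chosen crossing of a fixed threshold, one obtains lower bounds that do not depend on its history. The first observation was later put in the form of a pointwise inequality \cite{DJ,Jin}. We use this observation, with heat as the predator and fuel as the prey. Its original justification is lost, however:
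\begin{itemize}
\item In \cite{DGM} the prey recovers because it reproduces. Fuel is never replaced, so its value at a point records the whole past of the flame.
\item Fuel can diffuse towards a distant flame faster than heat diffuses back. Each dyadic scale of the past may thus remove a little fuel from a point while hardly warming it. Since the number of scales is unbounded, this could create \emph{dead zones}, both cold and empty, that would hold the flame back.
\end{itemize}
We show that dead zones do not exist. To do so we give each scale its own threshold, and restart the solution from the oldest scale at which the threshold is crossed.

\section{Main results}

Throughout, we fix $M_0>0$ and assume $0\leq T_0\leq M_0$. Unless stated otherwise, constants depend only on $N$, $\Lambda$, $f$ and $M_0$.

\subsection{Uniform spreading}

Our first theorem answers the question raised above.

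\begin{theorem}[Propagation]\label{th:spread}
Let Assumptions \ref{ass:L} and \ref{ass:f} hold. There are speeds $0<c_*<c^*<\infty$, and for each $\varepsilon>0$ a radius $R_\varepsilon$, such that the following holds for every compactly supported $T_0$.
\begin{itemize}
\item[$(i)$] $\displaystyle\lim_{t\to\infty}\sup_{|x|\geq c^*t}\big(T(t,x)+|1-Y(t,x)|\big)=0$.
\item[$(ii)$] If $T_0\geq\varepsilon$ on a ball of radius $R_\varepsilon$, then
\begin{equation}\label{inner}
\lim_{t\to\infty}\sup_{|x|\leq c_*t}\big(|T(t,x)-1|+Y(t,x)\big)=0.
\end{equation}
\item[$(iii)$] If $\liminf_{s\to0}s^{-1-2/N}f(s)>0$, then \eqref{inner} holds whenever $T_0$ is not zero almost everywhere.
\item[$(iv)$] If $f(s)=O(s^p)$ as $s\to0$ for some $p>1+2/N$, and $\|T_0\|_{L^1}+\|T_0\|_{L^\infty}$ is small enough, then $(T,Y)\to(0,1)$ uniformly as $t\to\infty$.
\end{itemize}
\end{theorem}

Statement $(iv)$ is the standard argument of Fujita \cite{Fuj}. Together with $(iii)$, it shows that the critical order for the hair-trigger effect is $1+2/N$, whatever the Lewis number and the flow.

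For KPP kinetics we can locate the flame exactly. Suppose that $A_1=A_1(x)$ is smooth and periodic. For $\xi\in\R^N$, let $k(\xi)$ be the principal periodic eigenvalue of $\phi\mapsto e^{\xi\cdot x}L_1(e^{-\xi\cdot x}\phi)$, and for $a>0$ set
\[
W_a=\{v\in\R^N:\ v\cdot\xi\leq k(\xi)+a\ \text{ for all }\xi\in\R^N\}.
\]

\begin{theorem}[KPP kinetics]\label{th:kpp}
Let Assumptions \ref{ass:L} and \ref{ass:f} hold, with $A_1=A_1(x)$ smooth and periodic. Assume that $a=f'(0)$ exists and that $f(s)\leq as$ for all $s\geq0$, with $a>0$. If $T_0$ is compactly supported and nontrivial, then as $t\to\infty$:
\begin{itemize}
\item[$(i)$] $(T,Y)(t,tv)\to(0,1)$ uniformly for $v$ in any closed set disjoint from $W_a$;
\item[$(ii)$] $(T,Y)(t,tv)\to(1,0)$ uniformly for $v$ in any compact subset of the interior of $W_a$.
\end{itemize}
\end{theorem}

Here $A_2$ need not be periodic, and it has no influence on the spreading set.

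\subsection{Pointwise bounds}

The two theorems above rest on the next two, in which $T_0$ need not have compact support.

\begin{theorem}[Boundedness]\label{th:bound}
Under Assumptions \ref{ass:L} and \ref{ass:f}~$(a)$, $(b)$, the solution of \eqref{sys}--\eqref{init} is global and $T\leq M$ for some constant $M$.
\end{theorem}

\begin{theorem}[No dead zones]\label{th:cold}
Under Assumptions \ref{ass:L} and \ref{ass:f}, there are $C,\gamma>0$ such that
\begin{equation}\label{cold}
1-Y(t,x)\leq C\,|\log T(t,x)|^{-\gamma}\qquad\text{whenever }0<T(t,x)\leq\tfrac12.
\end{equation}
\end{theorem}

If $T$ vanishes at some point with $t>0$, then $(T,Y)\equiv(0,1)$. Hence the enthalpy $T+Y$ always lies between two positive constants. This is the property that survives from the case $\Le=1$.

\begin{remark}
We do not prove that a single asymptotic speed exists for non-KPP kinetics. Kinetics with a positive ignition temperature are covered by Theorem~\ref{th:bound} only, and we leave their propagation open.
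\end{remark}

\subsection{Outline of the paper}

Section~\ref{sec:upper} collects linear estimates and treats the region ahead of the flame. Section~\ref{sec:cold}, which is the core of the paper, proves Theorem~\ref{th:cold} in three steps. In Section~\ref{sec:lower} we deduce that the temperature stays positive in a linearly expanding region. Theorem~\ref{th:bound} is used from Section~\ref{sec:ahead} onwards; its proof, which needs only Section~\ref{sec:linear}, is given in Section~\ref{sec:bound}. Section~\ref{sec:final} identifies the state behind the flame and completes the proofs of Theorems~\ref{th:spread} and~\ref{th:kpp}.

\section{Upper estimates on the spreading speed}\label{sec:upper}

\subsection{Linear estimates}\label{sec:linear}

We use the following results of Nash \cite{Nash} and Aronson \cite{Aro}; see also Osada \cite{Osa} for nonsymmetric matrices.

\begin{proposition}\label{pr:aronson}
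Under Assumption~\ref{ass:L}, $\partial_t-L_i$ has a fundamental solution $\Gamma_i(t,x;s,y)$, with integral $1$ in $x$ and in $y$. There is $\kappa=\kappa(N,\Lambda)\geq1$ such that, with $\tau=t-s>0$,
\begin{equation}\label{gauss}
\kappa^{-1}\tau^{-N/2}e^{-\kappa|x-y|^2/\tau}\leq\Gamma_i(t,x;s,y)\leq\kappa\,\tau^{-N/2}e^{-|x-y|^2/(\kappa\tau)}.
\end{equation}
For $\tau\geq\delta>0$, $\Gamma_i$ is continuous in $(s,y)$, with a modulus depending only on $N$, $\Lambda$ and $\delta$.
\end{proposition}

Let $P_i(t,s)$ be the operator with kernel $\Gamma_i(t,\cdot\,;s,\cdot)$, and set
\[
Z=1-Y,\qquad\omega=Yf(T).
\]
We extend $\omega$ by zero to negative times, and write $\omega(Q)=\iint_Q\omega$. Solutions are understood in the mild sense, so that for $0\leq s<t$
\begin{equation}\label{duh}
\begin{split}
T(t)&=P_1(t,s)T(s)+\int_s^tP_1(t,\sigma)\omega(\sigma)\,d\sigma,\\
Z(t)&=P_2(t,s)Z(s)+\int_s^tP_2(t,\sigma)\omega(\sigma)\,d\sigma,\qquad Z(0)=0.
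\end{split}
\end{equation}
By the usual contraction argument there is a unique solution as long as $T$ stays bounded. It is continuous for $t>0$, and satisfies $T\geq0$ and $0\leq Z\leq1$.

We record three elementary facts, whose constants depend only on $N$ and $\Lambda$. First, by \eqref{gauss}, the mass of $\Gamma_i$ in either variable on the set $|x-y|\geq\rho$ is at most $Ce^{-\rho^2/(C\tau)}$. Second, if $z\in B(y,r)$ and $0<t-s\leq4r^2$, then
\begin{equation}\label{mass}
\int_{B(y,r)}\Gamma_i(t,x;s,z)\,dx\geq c,\qquad\int_{B(y,r)}\Gamma_i(t,z;s,x)\,dx\geq c.
\end{equation}
Third, let $g_r(z)=r^{-N}e^{-|z|^2/(8\kappa r^2)}$. Let $\nu$ be a measure on $\R^N$ with $\nu(B(z,r))\leq m_1r^N$ for all $z$, and $\nu(B(z,r))\leq mr^N$ when $|z-y|\leq Kr$. Covering $\R^N$ by balls centred on a lattice gives
\begin{equation}\label{cover}
\int g_r(y-z)\,d\nu(z)\leq C\big(m+m_1e^{-K^2/C}\big).
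\end{equation}
The same holds for a Gaussian of any other fixed relative width.

The first lemma says that recently burnt fuel is visible both as heat and as missing fuel.

\begin{lemma}\label{lem:carl}
For all $t,r>0$ and $y\in\R^N$,
\[
\omega\big([t-4r^2,t]\times B(y,r)\big)\leq C\min\Big\{\int_{B(y,r)}T(t),\ \int_{B(y,r)}Z(t)\Big\}\leq Cr^N.
\]
\end{lemma}
\begin{proof}
Integrate \eqref{duh} over $B(y,r)$, and use \eqref{mass} and $Z\leq1$.
\end{proof}

The second one says that fuel cannot survive in a large warm region.

\begin{lemma}\label{lem:burn}
Let $V\leq1$ be a bounded mild solution of $\partial_tV=L_iV-h$ on $[t_1,t_1+\tau]$, with $h\geq0$ bounded. Let $\mu>0$, and assume that $h\geq\mu V$ on $[t_1,t_1+\tau]\times B(y,2r)$. Then
\[
V(t_1+\tau,\cdot)\leq e^{-\mu\tau}+Ce^{-r\sqrt\mu/C}\quad\text{on }B(y,r).
\]
This applies to $V=Y$ and $\mu=f(m)$ if $T\geq m$ on that cylinder.
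\end{lemma}
\begin{proof}
With $t_2=t_1+\tau$, we have
\[
V(t_2)=e^{-\mu\tau}P_i(t_2,t_1)V(t_1)+\int_{t_1}^{t_2}e^{-\mu(t_2-s)}P_i(t_2,s)(\mu V-h)(s)\,ds.
\]
The function $\mu V-h$ is nonpositive on $B(y,2r)$ and at most $\mu$ elsewhere. On $B(y,r)$ the integral is therefore at most $C\int_0^\infty\mu e^{-\mu\lambda-r^2/(C\lambda)}d\lambda$. We conclude with the inequality $\mu\lambda/2+r^2/(C\lambda)\geq r\sqrt{2\mu/C}$.
\end{proof}

\subsection{Ahead of the flame}\label{sec:ahead}

In the next two proofs we only estimate $T$. The statements on $Y$ then follow from Theorem~\ref{th:cold}.

\medskip
\begin{proof}[Proof of Theorem~\ref{th:spread} $(i)$]
Since $T\leq M$, we have $\omega\leq CT$, whence $T(t)\leq e^{Ct}P_1(t,0)T_0$. By \eqref{gauss}, this tends to $0$ uniformly on $|x|\geq c^*t$ if $c^*$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:spread} $(iv)$]
Let $\delta=\|T_0\|_{L^1}+\|T_0\|_{L^\infty}$, so that $P_1(t,0)T_0\leq C_1\delta(1+t)^{-N/2}$. As long as $T\leq2C_1\delta(1+t)^{-N/2}$, we have
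\[
\omega\leq C\delta^{p-1}(1+t)^{-N(p-1)/2}\,T.
\]
For small $\delta$, the integral of this coefficient over $(0,\infty)$ is less than $\log(3/2)$. Then $T\leq\frac32P_1(t,0)T_0$, and the bound persists for all times.
\end{proof}

\section{The fuel in the cold zone}\label{sec:cold}

We now prove Theorem~\ref{th:cold}. The point $(t,x)$ is fixed throughout this section. We split its past into the dyadic layers
\begin{equation}\label{layers}
I_j=(t-4r_j^2,\ t-r_j^2],\qquad r_j=2^j.
\end{equation}
Let $\beta\geq1$ and $\Theta\geq1$ be constants to be chosen, and let $K_j=\beta\sqrt{\log j}$. We call a scale $j\geq2$ \emph{active} if $r_j^2\leq t$ and
\begin{equation}\label{active}
\frac1{|B(y,r_j)|}\int_{B(y,r_j)}T(t-r_j^2,z)\,dz\geq\frac\Theta j\quad\text{for some $y$ with }|y-x|\leq K_jr_j.
\end{equation}
The threshold $\Theta/j$ is the temperature at which the Arrhenius law burns the fuel in a time much shorter than $r_j^2$. It is not summable in $j$, and the first step has to overcome this.

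We shall use one interpolation inequality. Let $\gamma=1/(2\kappa^2)$ and $G(\tau,z)=\tau^{-N/2}e^{-|z|^2/(2\kappa\tau)}$. If $\frac34(t-s)\leq t'-s\leq t-s$, then \eqref{gauss} gives
\begin{equation}\label{interp}
\Gamma_2(t',y;s,z)\leq C\,\Gamma_1(t,y;s,z)^{\gamma}\,G(t-s,y-z)^{1-\gamma}.
\end{equation}
Note also that $G(t-s,\cdot)\leq g_{r_j}$ for $s\in I_j$.

\subsection{First step: Inactive scales consume little fuel}

\begin{lemma}\label{lem:quiet}
One can choose $\beta$, depending only on $N$ and $\Lambda$, such that the following holds with $C$ independent of $\Theta$. Let $J\geq2$ and assume that no scale $j\geq J$ is active. Then, for $t-r_J^2/4\leq t'\leq t$ and $|y-x|\leq\frac34K_Jr_J$,
\[
D_J(t',y):=\iint_{s\leq t-r_J^2}\Gamma_2(t',y;s,z)\,\omega(s,z)\,dz\,ds\leq C\Theta J^{-\gamma}.
\]
\end{lemma}
\begin{proof}
For $j\geq J$, set
\[
H_j=\iint_{I_j\times\R^N}\Gamma_1(t,y;s,z)\,\omega,\qquad F_j=\iint_{I_j\times\R^N}g_{r_j}(y-z)\,\omega.
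\]
Both vanish if $r_j^2>t$, so assume that $r_j^2\leq t$. The average of $T(t-r_j^2)$ over $B(z,r_j)$ is at most $M$ for every $z$. It is at most $\Theta/j$ when $|z-y|\leq K_jr_j/4$, because $j$ is not active and $|y-x|\leq\frac34K_jr_j$. We choose $\beta$ so that the exponential in \eqref{cover}, with $K=K_j/4$, is at most $1/j$.

We apply \eqref{cover} first to the measure $T(t-r_j^2,z)\,dz$. With \eqref{duh}, this gives
\begin{equation}\label{tail}
\sum_{i\geq j}H_i\leq\big[P_1(t,t-r_j^2)T(t-r_j^2)\big](y)\leq\frac{C\Theta}{j}.
\end{equation}
We apply it next to the measure $\big(\int_{I_j}\omega\,ds\big)dz$, which Lemma~\ref{lem:carl} at time $t-r_j^2$ controls by the same averages. This gives
\begin{equation}\label{single}
F_j\leq\frac{C\Theta}{j}.
\end{equation}

Now group the layers into the blocks $\mathcal B_k=\{j:\ 2^kJ\leq j<2^{k+1}J\}$, $k\geq0$. By \eqref{interp} and H\"older's inequality, the contribution of $\mathcal B_k$ to $D_J(t',y)$ is at most
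\[
C\Big(\sum_{j\in\mathcal B_k}H_j\Big)^{\gamma}\Big(\sum_{j\in\mathcal B_k}F_j\Big)^{1-\gamma}\leq C\Big(\frac{\Theta}{2^kJ}\Big)^{\gamma}\Theta^{1-\gamma}.
\]
Here we used \eqref{tail} for the first factor, and \eqref{single} with $\sum_{j\in\mathcal B_k}1/j\leq1$ for the second. Summing over $k$ proves the lemma.
\end{proof}

\subsection{Second step: Restart from the oldest active scale}

At the oldest active scale the mixture is still fresh, by the previous lemma, and it is warm enough to ignite. We show that the resulting flame reaches $(t,x)$.

\begin{lemma}\label{lem:restart}
There are constants $\Theta$, $J_0$ and $c_0>0$ such that $T(t,x)\geq c_0$ whenever some scale $j\geq J_0$ is active.
\end{lemma}
\begin{proof}
We shall choose an integer $n$ first, then $\Theta$, and finally $J_0$. Let $j\geq J_0$ be the largest active scale, which exists since active scales satisfy $r_j^2\leq t$. Write $r=r_j$. Lemma~\ref{lem:quiet} applies with $J=j+1$. If $J_0$ is large in terms of $\Theta$, it yields
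\begin{equation}\label{fresh}
D_{j+1}\leq\tfrac14\quad\text{on }[t-r^2,t]\times B\big(x,(K_j+1)r\big).
\end{equation}

\paragraph{Step 1: missing fuel has become heat.}
Let $t'\in[t-r^2,t]$ and $|y-x|\leq K_jr$, and assume that $Y(t',\cdot)\leq\frac12$ on $B(y,r)$. We claim that, for $\delta>0$, $t'+\delta r^2\leq t''\leq t$ and $y''\in\R^N$,
\begin{equation}\label{heat}
T(t'',y'')\geq c_1\exp\Big(-\frac{C_1}\delta\Big(1+\frac{|y''-y|^2}{r^2}\Big)\Big),
\end{equation}
where $c_1$ and $C_1$ depend only on $N$ and $\Lambda$.

By \eqref{fresh}, $Z(t')-D_{j+1}(t')\geq\frac14$ on $B(y,r)$. Integrating over this ball, we get
\[
\frac{|B(y,r)|}4\leq\int_{t-4r^2}^{t'}\int_{\R^N}\Big(\int_{B(y,r)}\Gamma_2(t',y';s,z)\,dy'\Big)\omega(s,z)\,dz\,ds.
\]
The inner integral is at most $\min\{1,Ce^{-|z-y|^2/(Cr^2)}\}$. By Lemma~\ref{lem:carl} and \eqref{cover}, there is $K=K(N,\Lambda)$ such that the region $|z-y|\geq Kr$ contributes at most $|B(y,r)|/8$. Therefore
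\[
\omega\big([t-4r^2,t']\times B(y,Kr)\big)\geq|B(y,r)|/8.
\]
For $s\in[t-4r^2,t']$ we have $\delta r^2\leq t''-s\leq4r^2$. So \eqref{heat} follows from \eqref{duh} and the lower bound in \eqref{gauss}.

\paragraph{Step 2: a chain of ignitions.}
Fix an integer $n\geq\max\{2,16C_1\beta^2\}$ and let $\delta=1/(4n)$. Let $y_0$ be a point at which \eqref{active} holds. For $0\leq k\leq n$, set
\[
y_k=y_0+\frac kn(x-y_0),\qquad t_k=t-r^2+2(k+1)\delta r^2,
\]
and $Q_k=[t_k-\delta r^2,t_k]\times B(y_k,2r)$. We prove by induction on $k$ that
\begin{equation}\label{chain}
Y(t_k,\cdot)\leq\tfrac12\quad\text{on }B(y_k,r).
\end{equation}
Below, $c_n>0$ depends on $n$, $N$ and $\Lambda$, but not on $\Theta$ or $j$.

By \eqref{active}, \eqref{duh} and \eqref{gauss}, we have $T\geq c_n\Theta/j$ on $Q_0$. Suppose next that \eqref{chain} holds for some $k<n$. On $Q_{k+1}$ the distance to $y_k$ is at most $(K_j/n+2)r$, and the time is at least $t_k+\delta r^2$. Hence \eqref{heat} gives
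\[
T\geq c_1e^{-4nC_1(1+(K_j/n+2)^2)}\geq c_ne^{-8C_1K_j^2/n}\geq c_nj^{-1/2}\geq\frac{c_n\Theta}j\quad\text{on }Q_{k+1},
\]
provided that $J_0\geq\Theta^2$.

It remains to check that the bound $T\geq c_n\Theta/j$ on $Q_k$ implies \eqref{chain}. Choose $\Theta$ with $E/(c_n\Theta)\leq\log2$. For $J_0$ large, Assumption~\ref{ass:f}~$(c)$ gives $f(c_n\Theta/j)\geq2^{-j}=1/r$. Lemma~\ref{lem:burn} with $\mu=1/r$ then yields
\[
Y(t_k,\cdot)\leq e^{-\delta r}+Ce^{-\sqrt r/C}\leq\tfrac12\quad\text{on }B(y_k,r),
\]
again for $J_0$ large. This completes the induction.

Finally, $y_n=x$ and $t_n\leq t-r^2/4$. Applying \eqref{heat} once more, now with $\delta=1/4$, we obtain $T(t,x)\geq c_0:=c_1e^{-4C_1}$.
\end{proof}

\subsection{Third step: The pointwise inequality}

\begin{proof}[Proof of Theorem~\ref{th:cold}]
Since $Z\leq1$, it is enough to prove \eqref{cold} when $T(t,x)$ is small, and in particular less than $c_0$. By Lemma~\ref{lem:restart}, no scale $j\geq J_0$ is then active. Let $J\geq J_0$. We bound the depletion due to times $s\leq t-r_J^2$ by Lemma~\ref{lem:quiet}. For later times we use \eqref{interp}, H\"older's inequality and $\omega\leq f(M)$. This gives
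\[
Z(t,x)\leq CJ^{-\gamma}+C\,T(t,x)^\gamma\big(r_J^2f(M)\big)^{1-\gamma}\leq CJ^{-\gamma}+C4^JT(t,x)^\gamma.
\]
Take for $J$ the integer part of $\frac\gamma4|\log T(t,x)|$, which exceeds $J_0$ when $T(t,x)$ is small. The last term is then at most $CT(t,x)^{\gamma/2}$, and \eqref{cold} follows.
\end{proof}

\section{Lower estimates on the spreading speed}\label{sec:lower}

By Theorem~\ref{th:cold}, we can fix $\varepsilon_0\in(0,\frac12)$ such that
\begin{equation}\label{alt}
T(t,x)<\varepsilon_0\quad\Longrightarrow\quad Y(t,x)>\tfrac12.
\end{equation}
Thus the gas is hot wherever the fuel has been consumed, no matter where it was burnt.

\subsection{Large sparks}

\begin{lemma}\label{lem:step}
For each $\varepsilon>0$ there is $R_\varepsilon$ such that, if $R\geq R_\varepsilon$ and $T(t,\cdot)\geq\varepsilon$ on $B(y,R)$, then $T(t+R^2,\cdot)\geq\varepsilon_0$ on $B(y,2R)$.
\end{lemma}
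\begin{proof}
By \eqref{duh} and \eqref{gauss}, $T\geq c\varepsilon$ on $[t+R^2/2,t+R^2]\times B(y,4R)$. Since $f(c\varepsilon)>0$, Lemma~\ref{lem:burn} gives $Y(t+R^2,\cdot)\leq\frac12$ on $B(y,2R)$ for $R$ large. We conclude by \eqref{alt}.
\end{proof}

We may assume that $R_\varepsilon\geq R:=R_{\varepsilon_0}$ for all $\varepsilon$, and we set $c_*=1/(2R)$.

\begin{proposition}\label{pr:cone}
Assume that, at some time, $T\geq\varepsilon$ on a ball of radius $R_\varepsilon$. Then there are $\varepsilon_1>0$ and $t_1$ such that
\begin{equation}\label{cone}
T(t,x)\geq\varepsilon_1\qquad\text{for }t\geq t_1\text{ and }|x|\leq\tfrac32c_*t.
\end{equation}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:step}, $T(t_0,\cdot)\geq\varepsilon_0$ on some ball $B(y,R)$ at some time $t_0$. We claim that $T(t_0+kR^2,\cdot)\geq\varepsilon_0$ on $B(y,(k+1)R)$ for all $k\geq0$. To pass from $k$ to $k+1$, apply Lemma~\ref{lem:step} to every ball $B(y',R)$ with $|y'-y|\leq kR$. By \eqref{mass}, $T\geq c\varepsilon_0$ on $B(y,(k+1)R)$ at the intermediate times. The radius of this ball grows at the rate $1/R=2c_*$, which proves \eqref{cone}.
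\end{proof}

\subsection{The hair-trigger effect}

\begin{proposition}\label{pr:hair}
Under the hypotheses of Theorem~\ref{th:spread}~$(iii)$, \eqref{cone} holds.
\end{proposition}
\begin{proof}
In this proof the constants may depend on $T_0$. Let $p=1+2/N$, so that $f(s)\geq cs^p$ on $[0,\varepsilon_0]$. By Proposition~\ref{pr:cone}, it is enough to find arbitrarily large balls on which $T$ exceeds a fixed constant at some time.

\paragraph{Step 1: the total heat diverges.}
Let $Q_k=[4^k,2\cdot4^k]\times B(0,2^k)$. By \eqref{gauss}, $T\geq c2^{-kN}$ on $Q_k$. Suppose that $T\geq\varepsilon_0$ on at least half of $Q_k$ for infinitely many $k$. For such $k$, this holds on half of the ball at some time in $[4^k,2\cdot4^k]$. Then $T(4^{k+1},\cdot)\geq c\varepsilon_0$ on $B(0,2^k)$, and we are done.

Otherwise, for all large $k$, \eqref{alt} gives $\omega\geq c2^{-kNp}$ on half of $Q_k$. Since $Np=N+2$, we get $\omega(Q_k)\geq c$. Adding the contributions of the cylinders $Q_i$, $i<k$, in \eqref{duh}, we find for large $k$
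\begin{equation}\label{logk}
T(4^k,\cdot)\geq m_0:=ck2^{-kN}\quad\text{on }B(0,2^k).
\end{equation}

\paragraph{Step 2: thermal runaway.}
Let $0<m\leq\varepsilon_0/4$ and $\rho=Hm^{-1/N}$, where $H$ is a large constant. Assume that $T(t,\cdot)\geq m$ on $B(y,2\rho)$. By \eqref{mass}, $T\geq cm$ on $[t,t+\rho^2]\times B(y,2\rho)$.

The function $V=1-T/(4m)\leq1$ solves $\partial_tV=L_1V-h$ with $h=\omega/(4m)$. At points of this cylinder where $V>0$ we have $T<\varepsilon_0$, so that $h\geq\mu:=cm^{2/N}$ by \eqref{alt}. Hence $h\geq\mu V$ on the whole cylinder. As $\mu\rho^2=cH^2$, Lemma~\ref{lem:burn} gives $V(t+\rho^2,y)\leq\frac12$ for $H$ large, that is, $T(t+\rho^2,y)\geq2m$.

A lower bound $m$ on a ball is therefore doubled at a later time, at the cost of $2Hm^{-1/N}$ in the radius. We start from \eqref{logk} and iterate until the bound exceeds $\varepsilon_0/4$. The total loss of radius is at most $CHm_0^{-1/N}\leq Ck^{-1/N}2^k$. For large $k$, we obtain $T\geq\varepsilon_0/4$ on $B(0,2^{k-1})$ at some time.
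\end{proof}

\subsection{KPP kinetics}

We recall the Freidlin--G\"artner theorem \cite{GF,Wein,Rossi}. Let $A_1(x)$ be smooth and periodic, let $b>0$, and let $w$ solve
\begin{equation}\label{scalar}
\partial_tw=L_1w+bw(1-w)
\end{equation}
with a continuous, nontrivial, compactly supported datum taking values in $[0,1]$. Then $w(t,tv)\to1$ uniformly on compact subsets of the interior of $W_b$, and $w(t,tv)\to0$ uniformly on closed sets disjoint from $W_b$.

Dividing the eigenvalue equation by the eigenfunction $\phi$ and integrating over a period shows that $k(\xi)$ is the mean of $A_1\zeta\cdot\zeta$, where $\zeta=\nabla\log\phi-\xi$. Thus $k\geq0$, and
\begin{equation}\label{Wcont}
W_b\subset W_{b'}\subset(b'/b)\,W_b\qquad\text{for }0<b<b'.
\end{equation}

\begin{proposition}\label{pr:kpp}
Under the hypotheses of Theorem~\ref{th:kpp}, statement $(i)$ holds. Moreover, for each compact subset $\mathcal K$ of the interior of $W_a$,
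\[
\liminf_{t\to\infty}\ \inf_{v\in\mathcal K}T(t,tv)>0.
\]
\end{proposition}
\begin{proof}
Let $b>a$ and $M'=Mb/(b-a)$. Since $T\leq M$, we have $\omega\leq aT\leq bT(1-T/M')$. So $T/M'$ is a sub-solution of \eqref{scalar}, and $T(t,tv)\to0$ uniformly on closed sets disjoint from $W_b$. Letting $b\downarrow a$, we obtain $(i)$ from \eqref{Wcont} and Theorem~\ref{th:cold}.

Let now $0<b<a$. By Theorem~\ref{th:cold}, there is $\varepsilon>0$ such that $\omega\geq bT$ wherever $T\leq\varepsilon$. Hence $\omega\geq bT(1-T/\varepsilon)$ everywhere, and $T/\varepsilon$ is a super-solution of \eqref{scalar}. It is continuous and positive at time $1$. Choosing $b$ so that $\mathcal K$ lies in the interior of $W_b$ gives the second statement.
\end{proof}

\section{Boundedness of the temperature}\label{sec:bound}

The mechanism is the one behind the dissipativity theorem of \cite{DGM}: an abundant predator destroys the prey on which its growth depends. As in Section~\ref{sec:cold}, we apply it at the oldest scale at which a threshold is crossed.

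\medskip
\begin{proof}[Proof of Theorem~\ref{th:bound}]
Let $t_1$ be smaller than the maximal existence time. Let $M$ be the supremum of $T$ on $[0,t_1]\times\R^N$, and set $F=2+f(M)$. The constants below do not depend on $M$ or $t_1$.

Fix $(t,x)$ with $0<t\leq t_1$, and consider the layers \eqref{layers} for all $j\in\mathbb Z$. By Lemma~\ref{lem:carl} and \eqref{cover}, for every $\rho\geq0$,
\begin{equation}\label{shell}
\int_{I_j}\int_{|z-x|\geq\rho}\Gamma_1(t,x;s,z)\,\omega\,dz\,ds\leq Ce^{-\rho^2/(Cr_j^2)}.
\end{equation}

Fix $K\geq1$ such that $\Gamma_1(t,x;t-r^2,\cdot)$ has mass at most $\frac12$ outside $B(x,Kr)$, for every $r$. Call $j\geq0$ \emph{hot} if $r_j^2\leq t$ and the average of $T(t-r_j^2)$ over $B(x,Kr_j)$ is at least $\Theta_1$. In that case, by \eqref{gauss},
\begin{equation}\label{hot}
T\geq c_2\Theta_1\quad\text{on }[t-r_j^2/2,t]\times B(x,2r_j),
\end{equation}
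with $c_2=c_2(N,\Lambda)$. We fix $\Theta_1$ so that $f(c_2\Theta_1)>0$. If $j\geq0$ is not hot and $r_j^2\leq t$, then
\[
\big[P_1(t,t-r_j^2)T(t-r_j^2)\big](x)\leq C\Theta_1+\frac M2.
\]

Let $j$ be the largest hot index, with $j=-1$ if there is none, and let $r=r_j$. We use \eqref{duh} from time $t-4r^2$, or from time $0$ if $4r^2>t$. This gives
\[
T(t,x)\leq M_0+C+\frac M2+\mathcal I,\qquad\mathcal I=\int_{t-4r^2}^t\int_{\R^N}\Gamma_1(t,x;s,z)\,\omega\,dz\,ds.
\]

Suppose first that $r\leq F$. The times $s\geq t-1/F$ contribute at most $1$ to $\mathcal I$, since $\omega\leq F$. The other times are covered by at most $C\log F$ layers. So $\mathcal I\leq C\log F$ by \eqref{shell}.

Suppose now that $r>F$, so that $j$ is hot. By \eqref{hot} and Lemma~\ref{lem:burn},
\[
Y\leq Ce^{-r/C}\quad\text{on }[t-r^2/4,t]\times B(x,r).
\]
This cylinder contributes at most $Cr^2Fe^{-r/C}\leq Cr^3e^{-r/C}\leq C$ to $\mathcal I$. The layers $I_j$ and $I_{j-1}$ contribute at most $C$. By \eqref{shell} with $\rho=r$, what remains is at most $\sum_{i\leq j-2}Ce^{-r^2/(Cr_i^2)}\leq C$.

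Taking the supremum over $(t,x)$, we obtain in all cases
\[
M\leq C+C\log(2+f(M)).
\]
By Assumption~\ref{ass:f}~$(b)$, $M$ is bounded independently of $t_1$. In particular the solution is global.
\end{proof}

\section{Asymptotic behaviour in the burnt zone}\label{sec:final}

Since $T+Y$ is not conserved along the flame, the limit $T\to1$ requires an argument. The point is that, on the diffusive scale, the flame crosses a whole region instantaneously, so that the fuel burns where it stands.

\begin{proposition}\label{pr:final}
Let $T_0$ be compactly supported, let $\varepsilon>0$ and $\eta\in(0,1)$, and let $t_n\to\infty$ and $x_n\in\R^N$. If
\[
T\geq\varepsilon\quad\text{on }[(1-\eta)t_n,t_n]\times B(x_n,\eta t_n),
\]
then $(T,Y)(t_n,x_n)\to(1,0)$.
\end{proposition}
\begin{proof}
Constants may here depend on $\varepsilon$ and $\eta$. By Lemma~\ref{lem:burn},
\begin{equation}\label{gone}
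Y\leq Ce^{-t_n/C}\quad\text{on }[(1-\eta/2)t_n,t_n]\times B(x_n,\eta t_n/2).
\end{equation}
This proves the statement on $Y$. For $T$, it is enough to argue along a subsequence. Set
\[
(T_n,Z_n)(s,y)=(T,Z)(t_ns,x_n+\sqrt{t_n}\,y),\qquad\omega_n(s,y)=t_n\,\omega(t_ns,x_n+\sqrt{t_n}\,y).
\]
These functions satisfy \eqref{duh} with rescaled kernels $\Gamma_i^n$, to which Proposition~\ref{pr:aronson} applies uniformly in $n$. By Lemma~\ref{lem:carl}, $\omega_n([0,1]\times B(y,1))\leq C$ for all $y$. We may thus assume that $\omega_n$ converges vaguely to a measure $\omega_\infty$ on $[0,1]\times\R^N$. The same bound makes the tails of all the Gaussian integrals below uniformly small.

\paragraph{Step 1: $\omega_\infty$ is carried by a single time.}
By \eqref{gone}, $Z_n(1-\eta/2,\cdot)\to1$ locally uniformly. In view of \eqref{duh}, $\omega_\infty$ gives positive mass to $[0,1-\eta/2]\times\R^N$. Let $s_0\leq1-\eta/2$ be the infimum of the times in its support.

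By \eqref{duh} and \eqref{gauss}, on each compact subset of $(s_0,1]\times\R^N$ the functions $T_n$ are bounded below by a positive constant for large $n$. Lemma~\ref{lem:burn} then shows that $1-Z_n$ is exponentially small in $\sqrt{t_n}$ on such sets. Hence $Z_n\to1$ and $\omega_n\leq t_nf(M)(1-Z_n)\to0$, locally uniformly on $(s_0,1]\times\R^N$. It follows that $\omega_\infty=\delta_{s_0}\otimes\nu$ for some measure $\nu$ on $\R^N$.

\paragraph{Step 2: $\nu$ is the Lebesgue measure.}
Let $\varphi$ be continuous with compact support, and let $s\in(s_0,1)$. By \eqref{duh},
\[
\int\varphi\,Z_n(s)\,dy=\int_0^s\!\!\int\varphi_n(\sigma,z)\,\omega_n(\sigma,z)\,dz\,d\sigma,
\]
where $\varphi_n(\sigma,z)=\int\varphi(y)\Gamma_2^n(s,y;\sigma,z)\,dy$. The kernels have integral $1$ and satisfy \eqref{gauss}. Therefore
\[
|\varphi_n(\sigma,z)-\varphi(z)|\leq\vartheta(s-\sigma)\,e^{-|z|},
\]
for a bounded continuous function $\vartheta$ with $\vartheta(0)=0$, independent of $n$. Letting $n\to\infty$, we get $|\int\varphi\,dy-\int\varphi\,d\nu|\leq C\vartheta(s-s_0)$. Letting $s\downarrow s_0$ proves the claim.

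\paragraph{Step 3: conclusion.}
We have
\[
T(t_n,x_n)=[P_1(t_n,0)T_0](x_n)+\int_0^1\!\!\int\Gamma_1^n(1,0;\sigma,z)\,\omega_n\,dz\,d\sigma.
\]
The first term is $O(t_n^{-N/2})$. The times $\sigma\geq1-\eta/4$ contribute $O(t_ne^{-t_n/C})$, by \eqref{gone} inside the ball and by \eqref{gauss} outside it. For $\sigma\leq1-\eta/4$ the kernels $\Gamma_1^n(1,0;\cdot,\cdot)$ are equicontinuous. Along a subsequence they converge locally uniformly to a continuous function $\Gamma$ with $\int\Gamma(\sigma,z)\,dz=1$. By Steps 1 and 2,
\[
T(t_n,x_n)\to\int\Gamma(s_0,z)\,dz=1.
\]
\end{proof}

\begin{proof}[End of the proofs of Theorems~\ref{th:spread} and \ref{th:kpp}]
In cases $(ii)$ and $(iii)$ of Theorem~\ref{th:spread}, the bound \eqref{cone} holds by Propositions~\ref{pr:cone} and~\ref{pr:hair}. For $\eta$ small, every sequence with $t_n\to\infty$ and $|x_n|\leq c_*t_n$ then satisfies the hypothesis of Proposition~\ref{pr:final} for large $n$. This proves \eqref{inner}.

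For Theorem~\ref{th:kpp}~$(ii)$, let $x_n/t_n$ remain in a compact subset of the interior of $W_a$. Applying Proposition~\ref{pr:kpp} to a slightly larger compact set, we find again that the hypothesis of Proposition~\ref{pr:final} holds for $\eta$ small.
\end{proof}

\end{document}
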